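# On the optimal rate of strong approximation for the multivariate empirical process

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the exponent of the optimal rate in the Komlós–Major–Tusnády problem for the uniform empirical process in every dimension $d\ge3$. The smallest expected uniform distance between this process and a Brownian bridge is at least of order $n^{-1/2}(\log n)^{d-1}$ and at most of order $n^{-1/2}(\log n)^{d-1}(\log\log n)^{3/2}$. Both bounds rest on a truncation at the resolution where a single observation begins to stand out from the Gaussian fluctuations. The coupling is built from a multiplier process driven by Brownian motions.

## 1 Introduction

Gaussian approximations of empirical distribution functions are used throughout statistics, for instance for goodness-of-fit tests, confidence bands and change point procedures. Weak convergence is often too coarse for these purposes. One then constructs the data and the Gaussian process on a common probability space and bounds their distance (see Csörgő and Révész, 1981).

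Let $X_1,\dots,X_n$ be independent and uniform on $[0,1]^d$, and put
$$\alpha_n(t)=\sum_{i=1}^n\big(1_{\{X_i\le t\}}-t_1\cdots t_d\big),\qquad t\in[0,1]^d .$$
Let $B$ be the Brownian bridge, that is, the continuous centred Gaussian process with the covariance of $\alpha_1$. The basic quantity is
$$\Delta_n=\inf\ \mathbb E\,\|\alpha_n-\sqrt n\,B\|_\infty ,$$
where the infimum runs over all couplings of the sample and the bridge.

For $d=1$, Komlós, Major and Tusnády (1975) obtained the optimal order $\log n$. For $d=2$, Tusnády (1977) gave the bound $(\log n)^2$, which is proved in detail by Castelle and Laurent-Bonvalot (1998). For $d\ge3$, all upper bounds that we know from the literature grow like a power of $n$. Up to logarithms they are $n^{1/2-1/(4d-2)}$ (Borisov, 1982), $n^{1/2-1/(2d)}$ (Massart, 1989; Rio, 1994) and $n^{5/12}$ (Rio, 1996). These papers cover more general laws or classes of sets. In the other direction, Beck (1985) proved a lower bound of order $(\log n)^{(d-1)/2}$. Recent accounts are Cattaneo and Yu (2024) and Cattaneo, Masini and Underwood (2026).

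The contribution of the present paper is the estimate
$$c_d(\log n)^{d-1}\ \le\ \Delta_n\ \le\ C_d(\log n)^{d-1}(\log\log n)^{3/2}\qquad(d\ge3,\ n\text{ large}).\tag{1.1}$$
The correct exponent is therefore twice the one in Beck's bound.

Our method resembles the approach of Hoffmann and Dette (2018) to the jumps of a semimartingale. Inverting the truncation of Mancini (2009), they identify a jump by the fact that it exceeds a level which the Brownian part does not reach. They then recover the Gaussian limit of their empirical process from a multiplier process, conditionally on the data. We use none of their theorems, but the first idea serves as a heuristic (Remark 2.2), and the second has an analogue here. Each observation is a unit jump of $\alpha_n$. We truncate in frequency at the point where such a jump becomes visible above the Gaussian field, and this truncation produces the exponent $d-1$. Just below it, the Gaussian process is recovered from a multiplier process in continuous time.

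Several further ingredients have a history. The test function in the lower bound is a Gaussian multiplicative chaos (Kahane, 1985). It replaces the Riesz products of discrepancy theory and of the small ball problem (Halász, 1981; see also Talagrand, 1994). Hermite expansions of transport velocities by resampling go back to Bonis (2020). Couplings through martingale representations are used by Eldan, Mikulincer and Zhai (2020). We also use time reversal (Haussmann and Pardoux, 1986) and the forward–backward martingale argument of Lyons and Zheng (1988).

Section 2 fixes the notation and describes the truncation. The lower bound is stated in Section 3 and the upper bound in Section 4. The main arguments are given in Section 5, and the technical parts follow in Appendices A–C.

## 2 The basic setting

Throughout, $d\ge3$ is fixed, $n$ is large, and
$$L=\log n,\qquad \ell=\log L .$$
The letters $K$ and $c$ denote positive constants which depend only on $d$ and may vary between occurrences. We write $x\lesssim y$ for $x\le Ky$.

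The symbols $\|\cdot\|_q$ denote Lebesgue norms on the cube, which we identify with the torus $\mathbb T=\mathbb R^d/\mathbb Z^d$. Euclidean and Hilbert–Schmidt norms are written $|\cdot|$. For a random element $Y$ we put $\|Y\|_{(q)}=(\mathbb E|Y|^q)^{1/q}$ and $\|Y\|_*=\|Y\|_{(L)}$. Taking a maximum over $n^K$ variables increases a bound in $\|\cdot\|_*$ only by a constant factor. Finally, $e_k(x)=e^{2\pi \mathrm i k\cdot x}$.

**Definition 2.1.** The *shape* of $k\in\mathbb Z^d$ is the vector $\sigma(k)\in\mathbb N_0^d$ whose $i$-th entry is the least $j\ge0$ with $|k_i|<2^j$. For shapes, $|\sigma|$ denotes the $\ell^1$-norm. The *band* of $k$ is $b(k)=|\sigma(k)|$, and its *level* is $j(k)=\max_i\sigma_i(k)$.

Exactly $2^{|\sigma|}$ frequencies have shape $\sigma$. Hence band $b$ contains at most $2^b(b+1)^{d-1}$ frequencies. We set
$$A=10d,\qquad b_0=\lfloor\log_2(nL^{-A})\rfloor,\qquad b_1=\lfloor\log_2(nL^{2-d})\rfloor .$$
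The bands $1,\dots,b_0$ are called *low*. The $O(\ell)$ bands $b_0+1,\dots,b_1$ form the *window*.

**Remark 2.2.** The choice of $b_1$ is motivated as follows. Project the sample onto $D$ frequencies. One observation creates a peak of height $D$, while the corresponding Gaussian field stays below a level of order $\sqrt{nDL}$. Single jumps thus become visible when $D$ is of order $nL$. This is the number of frequencies in the bands up to $b_1$.

## 3 A lower bound for the approximation error

The first result does not use the law of the sample. It says that a typical path of the bridge is far from every configuration of $n$ points.

**Theorem 3.1.** *For each $\varepsilon\in(0,1)$ and all sufficiently large $n$, the following holds with probability at least $1-\varepsilon$. For all $x_1,\dots,x_n\in[0,1]^d$,*
$$\sup_{t\in[0,1]^d}\Big|\sum_{i=1}^n\big(1_{\{x_i\le t\}}-t_1\cdots t_d\big)-\sqrt n\,B(t)\Big|\ \ge\ c\,\varepsilon^2(\log n)^{d-1}.$$

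## 4 Strong approximation with the optimal exponent

**Theorem 4.1.** *For all sufficiently large $n$ there is a coupling of the sample and a Brownian bridge such that $D_n=\|\alpha_n-\sqrt nB\|_\infty$ satisfies*
$$\big(\mathbb E D_n^{\log n}\big)^{1/\log n}\le K(\log n)^{d-1}(\log\log n)^{3/2}.$$
*In particular, $D_n$ exceeds $e$ times the right-hand side with probability at most $1/n$.*

The two theorems have the following immediate consequence.

**Corollary 4.2.** *The estimate (1.1) holds, and $\log\Delta_n/\log\log n\to d-1$.*

**Remark 4.3.**

(i) By the quantile transformation, both theorems hold for every law on $\mathbb R^d$ with independent coordinates and continuous marginals.

(ii) We do not decide whether a power of $\log\log n$ is needed in (1.1). Dependent coordinates and the case $d=2$ are not covered.

(iii) The worst-case combinatorial discrepancy of $n$ points with respect to boxes has order $(\log n)^{d-1/2}$ (Nikolov, 2017; Wei, 2026; Wengiel, 2026). By Theorem 4.1, the Gaussian approximation error is of strictly smaller order.

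## 5 Proofs

Section 5.1 collects the tools, and Section 5.2 contains the proof of the lower bound. Section 5.3 reduces the upper bound to two propositions, which are proved in the appendices.

### 5.1 Auxiliary results

**Lemma 5.1.**

*(a) Let $g$ be the indicator of an axis-parallel box, and let $g_\sigma$ be its projection onto the frequencies of shape $\sigma$. Then $|\hat g(k)|\le2^{-b(k)}$ and $\sup_x\sum_\sigma|g_\sigma(x)|\lesssim1$.*

*(b) Let $k\in\mathbb Z^d$, let $\sigma^1,\dots,\sigma^r$ be shapes, and let $\bar\sigma=\sigma(k)\vee\sigma^1\vee\dots\vee\sigma^r$ be the coordinatewise maximum. The number of solutions of $k^1+\dots+k^r=k$ with $\sigma(k^l)=\sigma^l$ is at most $(2r)^d\,2^{|\sigma^1|+\dots+|\sigma^r|-|\bar\sigma|}$.*

*Proof.* Both assertions tensorize, so we argue in dimension one.

(a) The first bound follows from $|\hat g(k)|\le1\wedge(\pi|k|)^{-1}$. For $j\ge1$, the function $g_j$ is a difference of two translates of $\sum_{2^{j-1}\le k<2^j}\sin(2\pi ky)/(\pi k)$. For $|y|\le1/2$ this sum is $O(2^j|y|)$, and by Abel summation it is also $O((2^j|y|)^{-1})$. The minimum of these two bounds is summable in $j$, uniformly in $y$.

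(b) Let $j=\max_l\sigma^l$. A summand of shape $j$ is determined by the other summands, so there are at most $2^{\sum\sigma^l-j}$ solutions. If a solution exists, then $|k|<r2^j$, and hence $2^{\bar\sigma}\le2r\,2^j$. ∎

Let $N$ be a standard Gaussian vector in a Euclidean space. We write $I_r(T)$ for the multiple Wiener integral of a tensor $T$ of order $r$, so that
$$\exp\big(\langle y,N\rangle-|y|^2/2\big)=\sum_{r\ge0}I_r(y^{\otimes r})/r! .$$
For $q\ge2$, hypercontractivity (Janson, 1997, Theorem 5.10) and the Hanson–Wright inequality (Rudelson and Vershynin, 2013) give
$$\|I_r(T)\|_{(q)}\le q^{r/2}\|I_r(T)\|_{(2)}\le q^{r/2}\sqrt{r!}\,|T|,\tag{5.1}$$
$$\|I_2(T)\|_{(q)}\lesssim\sqrt q\,|T|+q\|T\|_{\rm op}.\tag{5.2}$$
For independent centred $Y_i$ in a Hilbert space, the inequalities of Pinelis (1994, Theorem 4.1) and Talagrand (1996) give
$$\Big\|\sum Y_i\Big\|_{(q)}\lesssim\sqrt q\Big(\sum\mathbb E|Y_i|^2\Big)^{1/2}+q\big\|\max_i|Y_i|\big\|_{(q)},\tag{5.3}$$
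$$\Big\|\sum Y_i\Big\|_{(q)}\lesssim\Big(\sum\mathbb E|Y_i|^2\Big)^{1/2}+\sqrt q\sup_{|y|\le1}\Big(\sum\mathbb E|\langle Y_i,y\rangle|^2\Big)^{1/2}+q\max_i\|Y_i\|_{(\infty)}.\tag{5.4}$$
A continuous martingale $M$ with $M_0=0$ satisfies (Barlow and Yor, 1982)
$$\|M_t\|_{(q)}\lesssim\sqrt q\,\|\langle M\rangle_t^{1/2}\|_{(q)}.\tag{5.5}$$

### 5.2 Proof of the result in Section 3

**Proof of Theorem 3.1.** Write $B(t)=W([0,t])-t_1\cdots t_d\,W([0,1]^d)$ with a white noise $W$, and let $\xi_k=W(\bar e_k)$. We use a small constant $\delta=\delta(d)$ and a parameter $\gamma\in(0,1)$. Put
$$m=\lfloor\log_2(nL^{2-d}/\gamma)\rfloor,\qquad \mathcal S=\{k:\ b(k)=m,\ k_1\cdots k_d\ne0\},\qquad w=\delta L^{2-d}2^{-m}.$$
For large $n$ we have $L\le m\le2L$. Define the real stationary Gaussian field
$$Y=\sqrt w\sum_{k\in\mathcal S}\omega_k\xi_ke_k,\qquad\omega_k=\prod_{i=1}^d(-\mathrm i\,\mathrm{sign}\,k_i).$$
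Its variance $v$ satisfies $v\le K\delta L\le L$. Let $\mathcal E=e^{Y-v/2}=\sum_{r\ge0}Q_r$ be the chaos expansion, so that $Q_0=1$ and $Q_1=Y$. With $\Pi$ the projection onto the bands $0,\dots,m$, set
$$\psi=\mathcal E-1-\Pi(\mathcal E-1-Y)=Y+\sum_{r\ge2}(1-\Pi)Q_r,\qquad F(x)=\int_{[x,1]}\psi(t)\,dt .$$

*Step 1: the spectrum of $Q_r$.* The field $Q_r$ has covariance $(\mathbb EY(t)Y(t'))^r/r!$. Its Fourier coefficients are therefore uncorrelated, and
$$\mathbb E|\hat Q_r(k)|^2=\frac{w^r}{r!}\,\#\{(k^1,\dots,k^r)\in\mathcal S^r:\ k^1+\dots+k^r=k\}.$$
We apply Lemma 5.1(b) and group the shapes by $\bar\sigma$. At most $(1+s-b(k))^{d-1}$ shapes $\bar\sigma\ge\sigma(k)$ have $|\bar\sigma|=s$. Each of them dominates at most $(1+m\wedge(s-m))^{d-1}$ shapes of band $m$. Thus
$$\mathbb E|\hat Q_r(k)|^2\le\frac{(2r)^d(\delta L^{2-d})^r}{r!}\sum_{s\ge m\vee b(k)}2^{-s}(1+s-b(k))^{d-1}\big(1+m\wedge(s-m)\big)^{r(d-1)}.$$
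For $x\ge0$ we have $(1+m\wedge x)^{r(d-1)}\le2^{x/2}(Kr)^r(r\wedge L)^{r(d-2)}$. For $r\le L$ this follows by maximizing $(1+x)^{r(d-1)}2^{-x/2}$. For $r>L$, first bound $r(d-2)$ of the factors by $1+m$. Consequently
$$\mathbb E|\hat Q_r(k)|^2\le q_r\,2^{-m}\big(1+(m-b(k))_+\big)^{d-1},\qquad q_r=(K\delta)^r(1\wedge r/L)^{r(d-2)}.\tag{5.6}$$

*Step 2: the $L^1$-norm of $\psi$.* Summing (5.6) over $b(k)\le m$ gives, for small $\delta$,
$$\mathbb E\|\Pi(\mathcal E-1-Y)\|_2^2\lesssim L^{d-1}\sum_{r\ge2}q_r\lesssim L^{d-1-2(d-2)}\le1 .$$
Since $\mathcal E>0$ has mean one, it follows that
$$\mathbb E\|\psi\|_1\lesssim1.\tag{5.7}$$

*Step 3: the level of $F$.* Let $F_r$ be the component of $F$ in the $r$-th chaos. Only bands $b\ge m$ of $Q_r$ contribute to it. Lemma 5.1(a) and (5.6) therefore give $\mathbb EF_r(x)^2\lesssim q_r4^{-m}L^{d-1}$.

Take a grid of mesh $n^{-3}$ and apply (5.1) with $q=2\vee(L/r)$. The $q$-th root of the number of grid points is at most $K^r$, so
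$$\mathbb E\max_{\rm grid}|F_r|\le(K\delta)^{r/2}(1\wedge r/L)^{r(d-3)/2}\,2^{-m}L^{(d-1)/2}\le(K\delta)^{r/2}r^{(d-3)/2}\,2^{-m}L .$$
We fix $\delta$ so small that this is summable in $r$. Rounding $x$ to the grid changes $F(x)$ by at most $Kn^{-3/2}\|\psi\|_2$, and $\mathbb E\|\psi\|_2^2\le e^v\le n$. Hence
$$n\,\mathbb E\|F\|_\infty\lesssim\gamma L^{d-1}.\tag{5.8}$$

*Step 4: conclusion.* Let $B_{\mathcal S}(t)=\sum_{k\in\mathcal S}\xi_k\int_{[0,t]}e_k$. The function $t\mapsto\int_{[0,t]}e_k$ equals $e_k/\prod_i(2\pi\mathrm ik_i)$ plus terms in bands below $m$, which are orthogonal to $\psi$. By the law of large numbers,
$$\sqrt n\int\psi B_{\mathcal S}=\sqrt{nw}\sum_{k\in\mathcal S}\frac{|\xi_k|^2}{\prod_i2\pi|k_i|}\ge c\sqrt\gamma\,L^{d-1}$$
with probability tending to one.

The process $B-B_{\mathcal S}$ is independent of $\psi$. Given $\psi$, the integral $\int\psi(B-B_{\mathcal S})$ is centred Gaussian with variance at most $\|F\|_2^2$. By (5.8) it is $o_{\mathbb P}(n^{-1/2})$.

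Now let $D$ be the supremum in the theorem. Integrating against $\psi$ gives
$$\|\psi\|_1D\ge\sqrt n\int\psi B-\Big|\sum_{i=1}^nF(x_i)-n\int F\Big|\ge\sqrt n\int\psi B-2n\|F\|_\infty .$$
By (5.7), (5.8) and Markov's inequality, we have $\|\psi\|_1\le K/\varepsilon$ and $2n\|F\|_\infty\le K\gamma L^{d-1}/\varepsilon$ outside an event of probability $\varepsilon/2$. None of these events involves the $x_i$. The assertion follows by taking $\gamma$ to be a small multiple of $\varepsilon^2$. ∎

### 5.3 Proof of the results in Section 4

Let $H$ and $H'$ be the spaces of real trigonometric polynomials with frequencies in the low bands and in the window, respectively. Both carry the $L^2$ inner product. Define $\varphi(x)\in H$ by $\langle\varphi(x),h\rangle=h(x)$ for $h\in H$. We identify even functions of $k$ with Fourier multipliers and set
$$\eta(k)=1\wedge2^{3(b(k)-b_0)/4},\qquad a=1-\eta,\qquad\Gamma_0(k)=2^{b(k)} .$$
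From now on $g$ is the indicator of a box, and $g^l$, $g^w$ are its projections onto $H$ and $H'$. None of the couplings below depends on $g$. If $Z\sim\mathcal N(0,\Gamma_0)$ in $H$, then Lemma 5.1(a) gives
$$\|\langle g,Z\rangle\|_*\lesssim L^{(d+1)/2}\le L^{d-1}.\tag{5.9}$$

Let $\nu$ be the law on $H$ of $\sum_{i=1}^na\varphi(X_i)+G$, where $G\sim\mathcal N(0,\Gamma_0+n(1-a^2))$ is independent of the sample. The first proposition makes the window Gaussian and creates a Gaussian component in the low bands. The second uses this component to remove the remaining jumps.

**Proposition 5.2.** *There are a uniform sample $X_1,\dots,X_n$ and two independent random vectors $O\sim\nu$ and $G'\sim\mathcal N(0,n\,\mathrm{Id}_{H'})$ such that for all $g$*
$$\Big\|\sum_ig^l(X_i)-\langle g,O\rangle\Big\|_*+\Big\|\sum_ig^w(X_i)-\langle g,G'\rangle\Big\|_*\lesssim L^{d-1}\ell^{3/2}.$$

**Proposition 5.3.** *There is a coupling of $O\sim\nu$ and $G''\sim\mathcal N(0,n\,\mathrm{Id}_H)$ such that $\|\langle g,O-G''\rangle\|_*\lesssim L^{(d+1)/2}\ell$ for all $g$.*

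**Proof of Theorem 4.1.** Take the variables of Proposition 5.2. Using fresh randomness, draw $G''$ from its conditional law given $O$ in Proposition 5.3. Then $G'$ and $G''$ are independent. Complete $n^{-1/2}(G''+G')$ to a white noise by adding independent Fourier coefficients, and let $B$ be the associated bridge.

By Lemma 5.1(a), the remainder $h=g-\int g-g^l-g^w$ satisfies $\|h\|_\infty\lesssim1$ and $n\|h\|_2^2\lesssim n2^{-b_1}L^{d-1}\lesssim L^{2d-3}$. Inequality (5.3) gives $\|\sum_ih(X_i)\|_*\lesssim L^{d-1}$, and the same bound holds for the Gaussian counterpart of this sum. Therefore
$$\|\alpha_n(t)-\sqrt nB(t)\|_*\lesssim L^{d-1}\ell^{3/2}\qquad\text{for every }t .$$
The bound persists for the maximum over a grid of mesh $1/n$.

If $t^-\le t\le t^+$ are the corners of a grid cell, then $\alpha_n(t^-)-d\le\alpha_n(t)\le\alpha_n(t^+)+d$. By Dudley's entropy bound and Gaussian concentration, the largest oscillation of $\sqrt nB$ over a cell is $O(\sqrt L)$ in $\|\cdot\|_*$. This proves the moment bound, and Markov's inequality gives the tail bound. ∎

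---

# Supplement: proofs of the two couplings

## A Proof of Proposition 5.2

### A.1 Main steps in the proof

Let $P_u$ be the heat semigroup on $\mathbb T$, with multiplier $e^{-u\lambda(k)}$, where $\lambda(k)=4\pi^2|k|^2$. The parameter $u$ ranges over $[u_0,u_1]=[n^{-6},L]$. All integrals in $u$ are taken over this interval, so that $\int du/u\lesssim L$.

For $x=(x_1,\dots,x_n)\in\mathbb T^n$, let $\rho_u(x,\cdot)$ be the density on $H$ of
$$O=\sum_{i=1}^n\big\{\eta P_u\varphi(x_i)+a\varphi(x_i+\zeta_i)\big\}+G.\tag{A.1}$$
Here $\zeta_i\sim\mathcal N(0,2u\,\mathrm{Id})$ and $G\sim\mathcal N(0,\Gamma_u)$ are independent, and
$$\Gamma_u=\Gamma_0+n(1-a^2)(1-P_u^2).$$
In all moment bounds $x$ is uniformly distributed. We introduce the scores
$$S=-\nabla_o\log\rho_u\in H,\qquad\Theta_i=\nabla_{x_i}\log\rho_u\in\mathbb R^d .$$
For a vector field $f$ on $\mathbb T$, a function $y\in H$ and $J\subset\{1,\dots,n\}$, put
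$$R_J(f)=\sum_{i\in J}f(x_i)\cdot\big(\Theta_i-(\nabla P_uS)(x_i)\big),$$
$$\Psi_J(f,y)=\sum_{i\in J}(f\cdot\nabla P_uy)(x_i)-|J|\int f\cdot\nabla P_uy .$$
We omit $J$ when it is the full index set. The relevant fields are $f_u^l=\nabla P_u\eta g^l$ and $f_u^w=\nabla P_ug^w$.

**Lemma A.1.** *There is a smooth field $\mu_u(x,o)\in H$, uniformly Lipschitz in $o$ for fixed $n$, such that*
$$\partial_u\rho=\Delta_x\rho-\mathrm{div}_o(\mu\rho),\qquad\langle g,\mu_u\rangle=-2R(f_u^l)-\Psi\big(f_u^l,(2-\eta)S\big).$$

In the next three lemmas, time is $s=u_1-u$, so $u$ decreases as time passes.

**Lemma A.2.** *On some filtered probability space there are adapted processes $X(u)=X(u_1)+\sqrt2\,W_{u_1-u}\in\mathbb T^n$ and $O(u)\in H$ with the following properties.*

*(a) $X(u_1)$ is uniform, and $W$ is a Brownian motion in the filtration generated by $X(u_1)$ and $W$.*

*(b) $dO/du=\mu_u(X(u),O(u))$, and given $X(u)$ the vector $O(u)$ has density $\rho_u(X(u),\cdot)$.*

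*(c) The process defined by $d\widetilde W=dW-\sqrt2\,\Theta\,ds$ is a Brownian motion in the full filtration.*

Inside integrals over $u$, the quantities $R$, $\Psi$, $S$ and $\Theta$ are evaluated at $(X(u),O(u))$.

**Lemma A.3.** *For $f_u\in\{f_u^l,f_u^w\}$ and $\chi\in\{1,2-\eta\}$,*
$$\Big\|\int R(f_u)\,du\Big\|_*+\Big\|\int\Psi(f_u,\chi S)\,du\Big\|_*\lesssim L^{d-1}\ell^{1/2}.$$

The last lemma concerns the multiplier process with multipliers $d\widetilde W_i$.

**Lemma A.4.** *On an extension of the space there is $G'\sim\mathcal N(0,n\,\mathrm{Id}_{H'})$, independent of $O(u_1)$, such that*
$$\Big\|\sqrt2\int\sum_if_u^w(X_i(u))\cdot d\widetilde W_i-\langle g,G'\rangle\Big\|_*\lesssim L^{d-1}\ell^{3/2}.$$

**Proof of Proposition 5.2.** The sample is $X_i=X_i(u_0)$. All frequencies involved satisfy $1\le|k|\lesssim n$. Hence $1-P_{u_0}\lesssim n^{-4}$ and $P_{u_1}\le n^{-30}$ on them, and $\|\nabla ag^l\|_\infty\lesssim nL^d$. From (A.1) and (5.9) we obtain
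$$\Big\|\langle g,O(u_0)\rangle-\sum_ig^l(X_i)\Big\|_*\lesssim L^{d-1}.$$
Lemmas A.1–A.3 give $\|\langle g,O(u_1)-O(u_0)\rangle\|_*\lesssim L^{d-1}\ell^{1/2}$.

At $u=u_1$, delete the terms $\eta P_u\varphi(x_i)$ from (A.1) and add an independent $\mathcal N(0,n(1-a^2)P_{u_1}^2)$ vector. This couples $O(u_1)$ with a vector $O\sim\nu$ at a cost of $o(1)$. We draw $O$ given $O(u_1)$ with fresh randomness, so that $O$ is independent of $G'$.

For the window, Itô's formula gives
$$\sum_iP_{u_0}g^w(X_i)-\sum_iP_{u_1}g^w(X_i(u_1))=\sqrt2\int\sum_if_u^w(X_i(u))\cdot d\widetilde W_i+2\int\sum_if_u^w(X_i(u))\cdot\Theta_i\,du .$$
The left-hand side equals $\sum_ig^w(X_i)+o(1)$. Since $f_u^w$ and $S$ have disjoint spectra, the sum in the last integral equals $R(f_u^w)+\Psi(f_u^w,S)$. Lemmas A.3 and A.4 complete the proof. ∎

### A.2 Proof of auxiliary results

**Proof of Lemma A.1.** Let $m_u(x)=\sum_i\eta P_u\varphi(x_i)$ and $D_\alpha=\partial_\alpha m_u$, where $\alpha$ runs through the $nd$ coordinates of $x$. The function $\tilde\rho(x,o)=\rho(x,o+m_u(x))$ is the density of $\sum_ia\varphi(x_i+\zeta_i)+G$. It therefore solves
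$$\partial_u\tilde\rho=\Delta_x\tilde\rho+\tfrac12\mathrm{div}_o(\dot\Gamma_u\nabla_o\tilde\rho).$$
Under the change of variables, $\partial_\alpha$ becomes $\partial_\alpha+\langle D_\alpha,\nabla_o\rangle$. The terms containing $\partial_um_u$ and $\Delta_xm_u$ cancel, because these two vectors are equal. This gives the asserted equation with
$$\mu=-2\sum_\alpha D_\alpha\Theta_\alpha+\sum_\alpha D_\alpha\langle D_\alpha,S\rangle+\tfrac12\dot\Gamma_uS .$$
Since $\frac12\dot\Gamma_u=n\eta(2-\eta)\lambda P_u^2$, we find
$$\langle g,\mu\rangle=\sum_if^l_u(x_i)\cdot\big(-2\Theta_i+(\nabla P_u\eta S)(x_i)\big)+n\int f_u^l\cdot\nabla P_u(2-\eta)S,$$
which is the second assertion.

For the regularity, note that $\rho_u(x,\cdot)$ is a mixture of Gaussians with covariance $\Gamma_u$ and bounded means. The mixing density is the heat kernel of $\mathbb T^n$, which is smooth and positive. Thus $S$ and $\Theta$ are affine in $o$ up to conditional expectations of bounded variables. The $o$-derivatives of these conditional expectations are conditional covariances of bounded variables, and so they are bounded. ∎

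**Proof of Lemma A.2.** Under a reference measure $\mathbb P_0$, let $X(u_1)$ be uniform, let $O(u_1)$ have conditional density $\rho_{u_1}(X(u_1),\cdot)$, and let $W$ be an independent Brownian motion. Solve the equation in (b) pathwise. Its flow is a diffeomorphism of $H$, whose Jacobian determinant $\mathcal J_s$ satisfies $d\mathcal J=-\mathcal J\,\mathrm{div}_o\mu\,ds$. Put
$$Z_s=\frac{\rho_u(X(u),O(u))\,\mathcal J_s}{\rho_{u_1}(X(u_1),O(u_1))}.$$
Itô's formula and Lemma A.1 give $dZ=\sqrt2\,Z\,\Theta\cdot dW$. For bounded $F$, the change of variables formula gives
$$\mathbb E_0\big[F(O(u))Z_s\mid X(u_1),W\big]=\int F(o)\rho_u(X(u),o)\,do .$$
With $F=1$ this shows that $Z$ is a martingale, and that $\mathbb P=Z_{u_1-u_0}\mathbb P_0$ leaves the law of $(X(u_1),W)$ unchanged. This proves (a). General $F$ gives (b), and (c) is Girsanov's theorem. ∎

The remaining proofs need some preparation. For a vector field $f$ put
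$$\Phi_{J,f}(k)=\sum_{i\in J}f(x_i)\bar e_k(x_i)-|J|\hat f(k).$$
For deterministic $f$ and a finite set $\mathcal A$ of frequencies, (5.4) gives
$$\big\|(\Phi_{J,f}(k))_{k\in\mathcal A}\big\|_*^2\lesssim n|\mathcal A|\,\|f\|_2^2+(nL+L^2|\mathcal A|)\,\|f\|_\infty^2.\tag{A.2}$$

Given numbers $\theta_\sigma\in[0,1]$, we call a real vector field $f$ *$\theta$-admissible* if
$$|\hat f(k)|\le u^{-1/2}\,\theta_{\sigma(k)}\,2^{-b(k)}\eta(k)\,1_{\{1\le b(k)\le b_1\}},$$
and *admissible* if this holds with $\theta\equiv1$. An admissible field satisfies $u\|f\|_2^2\lesssim2^{-b_0}L^{d-1}$ and $\sqrt u\|f\|_\infty\lesssim L^d$. By (5.3),
$$\big\|\max_{k\text{ low}}|\Phi_{J,f}(k)|\big\|_*\lesssim u^{-1/2}L^{(A+d)/2}.\tag{A.3}$$

A frequency is *active* at $u$ if $L^{-2A}\le u4^{j(k)}\le L^{2A}$. There are $O(\ell)$ active levels, and each level contains $O(L^{d-2})$ shapes of a given band $b\le b_1$. Hence
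$$\#\{k\text{ active}:b(k)\le b\}\lesssim2^bL^{d-2}\ell,\qquad u\lambda(k)e^{-2u\lambda(k)}\lesssim L^{-2A}\ \text{ for inactive }k.\tag{A.4}$$

Finally, let $\chi$ be a multiplier bounded by 2 which depends only on the shape and vanishes beyond band $b_1$. Lemma 5.1(a) and the gradient bound for the heat kernel give
$$\|\nabla P_u\chi g\|_\infty\lesssim u^{-1/2},\qquad\int\|\nabla P_u\chi g\|_2^2\,du\le\|\chi g\|_2^2 .\tag{A.5}$$

**Lemma A.5.**

*(a) If $f$ is deterministic and $\theta$-admissible, then*
$$\|R_J(f)\|_*\lesssim u^{-1}\big(L+\sqrt L\,\theta_*\big),\qquad\theta_*^2=\sum_{|\sigma|>b_0-A\log_2L}\theta_\sigma^2\,2^{-(|\sigma|-b_0)_+}.$$

*(b) Let $f$ and $\vartheta\ge0$ be functions of $(x_i)_{i\notin J}$, and let $f$ be $\vartheta$ times an admissible field. Then*
$$\|R_J(f)\|_*+\|\Psi_J(f,S)\|_*\lesssim u^{-1}L^d\|\vartheta\|_* .$$

*Proof.* We work with the representation (A.1) and write $G=\Gamma_u^{1/2}N$. Gaussian integration by parts gives
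$$S=\mathbb E[\Gamma_u^{-1}G\mid x,O],\qquad\Theta_i=(\nabla P_u\eta S)(x_i)+\frac1{2u}\mathbb E[\zeta_i\mid x,O].\tag{A.6}$$
Let $\zeta_i'$ be an independent copy of $\zeta_i$, and let $\mathbb E'$ denote integration over $\zeta_i'$. Put
$$y_i=\Gamma_u^{-1/2}a\big(\varphi(x_i+\zeta_i')-\varphi(x_i+\zeta_i)\big),\qquad\mathcal E_i=\exp\big(\langle y_i,N\rangle-|y_i|^2/2\big).$$
Exchange $\zeta_i$ with $\zeta_i'$ and apply the Cameron–Martin formula. For bounded $F$ and integrable $h$ this yields, conditionally on $x$,
$$\mathbb E\big[F(O)h(\zeta_i,\zeta_i')\big]=\mathbb E\big[F(O)h(\zeta_i',\zeta_i)\,\mathcal E_i\big].$$
Taking $h=\zeta_i$ and $h=\zeta_i-\zeta_i'$, we obtain
$$\mathbb E[\zeta_i\mid x,O]=\mathbb E\big[\mathbb E'\,z_i(\mathcal E_i-1)\mid x,O\big]\quad\text{both for }z_i=\zeta_i'\text{ and for }z_i=\tfrac12(\zeta_i'-\zeta_i).\tag{A.7}$$
In either case, the mean of $z_i\langle y_i,N\rangle/(2u)$ over $(\zeta_i,\zeta_i')$ is $(\nabla P_ua\Gamma_u^{-1}G)(x_i)$. Since $a+\eta=1$, it follows that
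$$uR_J(f)=\mathbb E\Big[\sum_{r\ge1}\frac1{r!}\sum_{i\in J}I_r(T_{r,i})\ \Big|\ x,O\Big],\qquad T_{r,i}=\tfrac12\mathbb E'\big[(f(x_i)\cdot z_i)\,y_i^{\otimes r}\big],$$
where for $r=1$ the conditional mean given $x_i$ is subtracted from $T_{1,i}$.

We apply Lemma C.1 with $\beta=b_0$, $s=n$ and $\kappa=1$, so that $w=1/(n\eta)$. Let $M_i=1+(|\zeta_i|+|\zeta_i'|)/\sqrt u$. From $\Gamma_u\gtrsim n\eta\,(1\wedge u\lambda)$ we get $|\hat y_i(k)|^2\lesssim M_i^2w(k)$. Thus (C.1) holds with $Z_i=\sqrt u|f(x_i)|$ and $M_{r,i}=K^{r+1}\mathbb E'M_i^{r+1}$. Integration over $x_i$ gives (C.2).

Split $f$ at the band $b_0-A\log_2L$.

* For the upper part take $z_i=\zeta_i'$. Then $T_{1,i}=0$, and Lemma C.1 together with (5.2) gives the bound $K(L+\sqrt L\theta_*)$.
* For the lower part take $z_i=\frac12(\zeta_i'-\zeta_i)$. Then $\mathbb ET_{1,i}=0$, and $\mathbb ET_{2,i}=0$ by antisymmetry. Moreover, (C.1) holds with $\delta=L^{-A/4}$. As $A/4\ge2d+1$, Lemma C.1 gives the bound $K$.

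Jensen's inequality now proves (a).

For (b), we apply the same bounds conditionally on $(x_i)_{i\notin J}$. This settles $R_J(f)$. By (A.6), $\Psi_J(f,S)$ is a conditional expectation of $\Psi_J(f,\Gamma_u^{-1}G)$. Given $x$, the latter is centred Gaussian with variance at most
$$\max_{k\text{ low}}|\Phi_{J,f}(k)|^2\sum_{k\text{ low}}\frac{\lambda(k)e^{-2u\lambda(k)}}{\Gamma_u(k)}\lesssim\max_{k\text{ low}}|\Phi_{J,f}(k)|^2\;u^{-1}L^{d-1-A}.$$
The claim follows from (A.3). ∎

**Proof of Lemma A.3.** Up to a constant factor, $f_u$ is $\theta$-admissible with $\theta_\sigma=\min(\sqrt u\,2^j,\,1/(\sqrt u\,2^j))$, where $j=\max_i\sigma_i$. Since $\int\theta_\sigma^2\,du/u\lesssim1$, we have $\int\theta_*^2\,du/u\lesssim L^{d-1}\ell$. Lemma A.5(a) and the Cauchy–Schwarz inequality give
$$\int\|R(f_u)\|_*\,du\lesssim L^2+L^{(d+1)/2}\ell^{1/2}\lesssim L^{d-1}\ell^{1/2}.$$

For $\Psi$ we need cancellation in $u$. Split $\{1,\dots,n\}$ into two sets $J$ and $J'$ whose sizes differ by at most one. By symmetry it suffices to treat $\Psi_J$. Let $\Phi^{\rm act}$ and $\Phi^{\rm in}$ be the vector fields with Fourier coefficients $\Phi_{J,f_u}(k)$ on the active and on the inactive low frequencies, respectively. Put $f_u'=\chi\Phi^{\rm act}/|J'|$. Parseval's identity gives
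$$\Psi_J(f_u,\chi S)=\int\Phi^{\rm in}\cdot\nabla P_u\chi S+|J'|\int f_u'\cdot\nabla P_uS .$$
By the definitions of $R$ and $\Psi$, this equals
$$\int\Phi^{\rm in}\cdot\nabla P_u\chi S\;-\;R_{J'}(f_u')\;-\;\Psi_{J'}(f_u',S)\;+\;\sum_{i\in J'}f_u'(x_i)\cdot\Theta_i .\tag{A.8}$$

In the first term we replace $S$ by $\Gamma_u^{-1}G$, as in the proof of Lemma A.5(b). Using $\Gamma_u\ge\Gamma_0$, (A.3) and (A.4), we bound its norm by $Ku^{-1}L^{d+1/2-A/2}\lesssim u^{-1}$.

On the low bands $2^{-b(k)}\eta(k)\ge2^{-b_0}$. So $f_u'$ is $\vartheta$ times an admissible field, where
$$\vartheta=K\sqrt u\,2^{b_0}n^{-1}\max_{k\text{ low}}|\Phi_{J,f_u}(k)|,\qquad\|\vartheta\|_*\lesssim L^{(d-A)/2}.$$
By Lemma A.5(b), the second and third terms of (A.8) also have norm $O(u^{-1})$. After integration, the first three terms contribute $O(L)$.

By Lemma A.2, the integral of the last term is
$$\frac1{\sqrt2}\int\sum_{i\in J'}f_u'(X_i(u))\cdot dW_i-\frac1{\sqrt2}\int\sum_{i\in J'}f_u'(X_i(u))\cdot d\widetilde W_i .$$
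The integrand is a bounded function of $u$ and $X(u)$ alone. The first integral is therefore a martingale in the filtration of Lemma A.2(a), and the second is a martingale in the full filtration. Both have quadratic variation $\int q_u\,du$, where $q_u=\sum_{i\in J'}|f_u'(X_i(u))|^2$.

Given $(X_i(u))_{i\in J}$, the variable $q_u$ is a sum of independent terms. By (5.3), its conditional $L^{L/2}$-norm is at most
$$K\big(n\|f_u'\|_2^2+L\|f'_u\|_\infty^2\big)\lesssim(n+L\dim H)\|f_u'\|_2^2\lesssim n^{-1}\|\Phi^{\rm act}\|_2^2 .$$
Now (A.2), (A.4) and (A.5) give
$$\int\|q_u\|_{(L/2)}\,du\lesssim\int\Big(2^{b_0}L^{d-2}\ell\,\|f_u\|_2^2+\frac Lu\Big)du\lesssim L^{2d-3}\ell .$$
An application of (5.5) finishes the proof. ∎

**Lemma A.6.** *Let $\Lambda$ be an operator on a Euclidean space such that $\Sigma=\mathrm{Id}+\Lambda+\Lambda^*\ge0$. Then there is an operator $T$, Borel measurable in $\Lambda$, with $TT^*=\Sigma$ and $|(T-\mathrm{Id})^*f|\le2|\Lambda^*f|$ for all $f$.*

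*Proof.* Let $\Sigma_t=\mathrm{Id}+t(\Lambda+\Lambda^*)\ge(1-t)\mathrm{Id}$. For $t<1$, solve $\dot T_t=\Lambda\Sigma_t^{-1}T_t$ with $T_0=\mathrm{Id}$. Both $T_tT_t^*$ and $\Sigma_t$ solve $\dot C=\Lambda\Sigma_t^{-1}C+C\Sigma_t^{-1}\Lambda^*$, so they coincide. Consequently
$$|\dot T_t^*f|^2=\langle\Lambda^*f,\Sigma_t^{-1}\Lambda^*f\rangle\le|\Lambda^*f|^2/(1-t).$$
Take $T=\lim_{t\uparrow1}T_t$. ∎

**Proof of Lemma A.4.** Let $V=(H')^d$. Define $E_u:V\to\mathbb R^{nd}$ by $E_uf=n^{-1/2}(f(X_i(u)))_{i\le n}$, and put $\Sigma_u=E_u^*E_u$.

For $b_0<b\le b_1$, let $\pi_b$ project $V$ onto the active frequencies of band $b$. Let $\pi_{b_1+1}$ project onto all inactive frequencies. Define
$$\Lambda_u^*=\sum_b\Big(\tfrac12\pi_b+\sum_{b'<b}\pi_{b'}\Big)(\Sigma_u-\mathrm{Id})\pi_b .$$
Then $\Sigma_u=\mathrm{Id}+\Lambda_u+\Lambda_u^*$. Let $T_u$ be the operator of Lemma A.6. Since $|E_uf|=|T_u^*f|$ for all $f$, the operator $Q_u=E_u(T_u^*)^+$ is a partial isometry with $Q_uT_u^*=E_u$. Here $+$ denotes the pseudoinverse.

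With an independent Brownian motion $W'$ in $V$, set
$$d\overline W=Q_u^*\,d\widetilde W+(\mathrm{Id}-Q_u^*Q_u)\,dW'.$$
By Lévy's theorem, $\overline W$ is a Brownian motion in the enlarged filtration. In particular it is independent of $O(u_1)$. The multiplier process in the lemma equals $\sqrt{2n}\int\langle T_u^*f_u^w,d\overline W\rangle$.

The Gaussian vector $h\mapsto\sqrt{2n}\int\langle\nabla P_uh,d\overline W\rangle$ on $H'$ has covariance $n(P_{u_0}^2-P_{u_1}^2)$. Adding an independent Gaussian vector with covariance $O(n^{-3})$, we obtain $G'\sim\mathcal N(0,n\,\mathrm{Id}_{H'})$. By (5.5), Lemma A.6 and Minkowski's inequality, the norm in the lemma is at most
$$o(1)+K\sqrt L\sum_b\Big(n\int\Big\|\sum_{b'\le b}\pi_{b'}(\Sigma_u-\mathrm{Id})\pi_bf_u^w\Big\|_*^2\,du\Big)^{1/2}.$$
The Fourier coefficients of $(\Sigma_u-\mathrm{Id})f$ are $\Phi_{\{1,\dots,n\},f}(k)/n$. For $b\le b_1$, the estimates (A.2), (A.4) and (A.5) bound the expression in parentheses by
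$$K\,2^bL^{d-2}\ell\cdot2^{-b}L^{d-1}+KL^2\ell\int\frac{du}u\lesssim L^{2d-3}\ell .$$
For the inactive part $f=\pi_{b_1+1}f_u^w$, (A.4) gives $u\|f\|_2^2\lesssim2^{-b_0}L^{d-1-2A}$ and $\sqrt u\|f\|_\infty\lesssim L^{d-A}$. As $\dim V\lesssim nL$, (A.2) shows that this part contributes $O(1)$ to the sum. There are $O(\ell)$ values of $b$, and the lemma follows. ∎

## B Proof of Proposition 5.3

For $t\in[0,1]$ let
$$O_t=(1-t)\sum_{i=1}^na\varphi(X_i)+C_t^{1/2}N,\qquad C_t=\Gamma_0+n\big(1-(1-t)^2a^2\big)\ge n(\eta\vee t),$$
where $N$ is standard Gaussian in $H$ and independent of the sample. Then $O_0\sim\nu$ and $O_1\sim\mathcal N(0,\Gamma_0+n)$. By (5.9) it suffices to couple these two laws.

*Step 1: the evolution of the law.* Let $X_i'$ be an independent copy of $X_i$, and let $\mathbb E'$ integrate over it. Put $t_*=L^{-A}$ and
$$v_i=(1-t)a\big(\varphi(X_i')-\varphi(X_i)\big),\qquad z_i=\begin{cases}a\varphi(X_i'),&t\ge t_*,\\ \frac12a\big(\varphi(X_i')-\varphi(X_i)\big),&t<t_*.\end{cases}$$
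Let $F(o)=e^{\mathrm i\langle h,o\rangle}$ with $h\in H$. Then
$$\frac d{dt}\mathbb EF(O_t)=-\sum_i\mathbb E\langle\nabla F(O_t),a\varphi(X_i)\rangle+n(1-t)\,\mathbb E\langle\nabla^2F(O_t),a^2\rangle .$$
The exchange argument used for (A.7) gives
$$\mathbb E\langle\nabla F(O_t),a\varphi(X_i)\rangle=\mathbb E\langle\nabla F(O_t+v_i)-\nabla F(O_t),z_i\rangle .$$
We expand in $v_i$ and use $\mathbb E\,z_i\otimes v_i=(1-t)a^2$. This yields
$$\frac d{dt}\mathbb EF(O_t)=-\sum_{r\ge1}\frac1{r!}\sum_i\mathbb E\langle\nabla^{r+1}F(O_t),D_{r,i}\rangle,\qquad D_{r,i}=\mathbb E'[z_i\otimes v_i^{\otimes r}],\tag{B.1}$$
where for $r=1$ the mean is subtracted from $D_{1,i}$. If $t\ge t_*$, then $D_{1,i}=0$. If $t<t_*$, then $\mathbb ED_{2,i}=0$ by antisymmetry.

*Step 2: the velocity.* Only the symmetrization $D^{\rm sym}_{r,i}$ of $D_{r,i}$ enters (B.1). We may therefore move the highest band into the first index. In Fourier coordinates, define
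$$D^{\max}_{r,i}(k^0,\dots,k^r)=(r+1)\,\frac{1_{\{b(k^l)\le b(k^0)\text{ for all }l\}}}{\#\{l\ge0:\ b(k^l)=b(k^0)\}}\;D^{\rm sym}_{r,i}(k^0,\dots,k^r).$$
This tensor again has symmetrization $D^{\rm sym}_{r,i}$. Define $V_t\in H$ by
$$\langle h,V_t\rangle=-\sum_{r\ge1}\frac1{r!}\sum_iI_r\big((C_t^{-1/2})^{\otimes r}D^{\max}_{r,i}(h,\cdot)\big).$$
For fixed $n$ the vectors $z_i$ and $v_i$ are bounded, so the series converges in $L^2(\mathbb P)$, uniformly in $t$. Gaussian integration by parts turns (B.1) into
$$\frac d{dt}\mathbb EF(O_t)=\mathbb E\langle\nabla F(O_t),V_t\rangle .$$
By Fourier inversion this holds for all $F\in C_c^\infty(H)$. The laws of $O_t$ thus solve the continuity equation with the square integrable velocity $\mathbb E[V_t\mid O_t=\cdot\,]$.

By the superposition principle (Ambrosio, Gigli and Savaré, 2008, Theorem 8.2.1), there is a random integral curve $\bar O_t$ of this velocity which has the law of $O_t$ for every $t$. The inequalities of Minkowski and Jensen give
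$$\|\langle g,\bar O_1-\bar O_0\rangle\|_*\le\int_0^1\|\langle g,V_t\rangle\|_*\,dt.\tag{B.2}$$

*Step 3: the estimate.* For $1\le\beta\le b_0$, let $g^{(\beta)}$ be the part of $g$ in band $\beta$, and let $\eta_\beta$ be the value of $\eta$ on this band. We apply Lemma C.1 with
$$T_{r,i}=t\,(C_t^{-1/2})^{\otimes r}D_{r,i}^{\max}(g^{(\beta)},\cdot),\qquad s=n(\eta_\beta\vee t),\qquad\kappa=t,\qquad\delta=1,\qquad\theta_\sigma=1_{\{|\sigma|=\beta\}} .$$
The assumptions are verified as follows.

* We have $s\ge n2^{\beta-b_0}\ge2^\beta L^A$, and $C_t^{-1}\le w$ on the bands up to $\beta$.
* The Fourier coefficients of $z_i$ and $v_i$ are bounded by 2. Hence (C.1) holds with $Z_i=t(|g^{(\beta)}(X_i)|+\|g^{(\beta)}\|_2)$ and $M_{r,i}=(r+1)2^r$.
* By translation invariance, $\mathbb ED_{r,i}$ vanishes unless its frequencies sum to zero. This gives (C.2).

The means of order one vanish, and so do the means of order two when $t<t_*$. For $t\ge t_*$, the matrices $\bar T$ of Lemma C.1(iii) belonging to different $\beta$ have disjoint supports, namely $\{b(k^1+k^2)=\beta\}$. Their sum therefore has Hilbert–Schmidt norm $O(L^{d/2})$ and operator norm $O(L)$. By (5.2), it contributes $O(L^{(d+1)/2})$. Altogether,
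$$t\,\|\langle g,V_t\rangle\|_*\lesssim L^{-2}\sum_{\beta=1}^{b_0}\Big(\sqrt t+\frac t{\eta_\beta\vee t}\Big)+1_{\{t<t_*\}}\sqrt t\,L^{2d+2}+1_{\{t\ge t_*\}}L^{(d+1)/2}.$$
Since $\eta_\beta\ge1/n$ and $\log(1/t_*)=A\ell$, the right-hand side of (B.2) is $O(L^{(d+1)/2}\ell)$. ∎

## C A moment bound for sums of Gaussian chaoses

Let $\beta\in\{1,\dots,b_0\}$, $2^\beta L^A\le s\le n$, $0<\kappa\le s/n$ and $\delta,\theta_\sigma\in[0,1]$. Put
$$\upsilon(k)=2^{-b(k)}\big(1\wedge2^{3(b(k)-\beta)/4}\big),\qquad w(k)=s^{-1}2^{3(\beta-b(k))/4}\,1_{\{1\le b(k)\le\beta\}},\qquad\bar w=\sum_kw(k).$$
Let $|J|\le n$. For $i\in J$, let $(T_{r,i})_{r\ge1}$ be independent, identically distributed sequences of tensors $T_{r,i}\in H^{\otimes r}$, independent of $N$. We assume that
$$|T_{r,i}|\le Z_iM_{r,i}\,\bar w^{r/2},\qquad Z_i\lesssim\kappa L^d,\qquad\|Z_i\|_{(2)}\lesssim\delta\kappa\,2^{-\beta/2}L^{d/2}.\tag{C.1}$$
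Here $Z_i$ and $M_{r,i}$ are non-negative and independent, and $\|M_{r,i}\|_{(q)}\le(Krq)^{(r+1)/2}$ for all $q\ge2$. For $r\ge2$ and $k=k^1+\dots+k^r$, we assume further that
$$|\mathbb E\hat T_{r,i}(k^1,\dots,k^r)|\le(Kr)^{(r+1)/2}\,\kappa\,\theta_{\sigma(k)}\upsilon(k)\prod_{l=1}^r\sqrt{w(k^l)}.\tag{C.2}$$

**Lemma C.1.** *Let $U_r=\sum_{i\in J}I_r(T_{r,i})/r!$ and $\bar U_r=|J|\,I_r(\mathbb ET_{r,i})/r!$. Then:*

*(i) $\|U_1-\bar U_1\|_*\lesssim\sqrt\kappa\,(\delta+L^{-A/2})L^{2d+1}$ and $\sum_{r\ge2}\|U_r-\bar U_r\|_*\lesssim\sqrt\kappa\,L^{-2}$.*

*(ii) $\sum_{r\ge3}\|\bar U_r\|_*\lesssim(\kappa n/s)L^{-2}$.*

*(iii) The matrix $\bar T=|J|\,\mathbb ET_{2,i}$ satisfies $|\bar T|^2\lesssim\sum_\sigma\theta_\sigma^22^{-(|\sigma|-\beta)_+}$ and $\|\bar T\|_{\rm op}\lesssim1$.*

*Proof.* Let $\epsilon=2^\beta/s\le L^{-A}$, so that $\bar w\lesssim\epsilon L^{d-1}$.

(i) Apply (5.1) conditionally on the tensors, and then (5.3). This gives
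$$\|U_r-\bar U_r\|_*\lesssim\frac{L^{r/2}}{\sqrt{r!}}(KrL)^{(r+1)/2}\big(\sqrt{nL}\,\|Z_i\|_{(2)}+\kappa L^{d+1}\big)\bar w^{r/2}.$$
Since $\kappa^2n/s\le\kappa$, the right-hand side is at most
$$K\big(\sqrt\kappa\,\delta\epsilon^{-1/2}+\kappa\big)L^{d+3/2}\,(K\epsilon L^{d+1})^{r/2}.$$
Both claims follow from $A=10d$.

(iii) Consider the entries of $\bar T$ with $\sigma(k^1)=\sigma^1$, $\sigma(k^2)=\sigma^2$ and $\sigma(k^1+k^2)=\tau$. Put $\bar\sigma=\sigma^1\vee\sigma^2\vee\tau$. By (C.2) and Lemma 5.1(b), the sum of their squared moduli is at most $K(\kappa n/s)^2\theta_\tau^2\,2^{E}$, where
$$\begin{aligned}E&=2\beta-|\tau|-|\bar\sigma|-\tfrac32(\beta-|\tau|)_+-\tfrac14(2\beta-|\sigma^1|-|\sigma^2|)\\&=-\tfrac32(|\tau|-\beta)_+-\tfrac12(|\bar\sigma|-|\tau|)-\tfrac14(2|\bar\sigma|-|\sigma^1|-|\sigma^2|).\end{aligned}$$
Since $|\sigma^l-\tau|\le2|\bar\sigma|-|\sigma^l|-|\tau|$, we obtain
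$$E\le-(|\tau|-\beta)_+-\tfrac14\big(|\sigma^1-\tau|+|\sigma^2-\tau|\big).$$
Summation over all three shapes gives the Hilbert–Schmidt bound. Summation over $\tau$ alone shows that the block $(\sigma^1,\sigma^2)$ has norm $O(2^{-|\sigma^1-\sigma^2|/16})$. Schur's test then gives $\|\bar T\|_{\rm op}\lesssim1$.

(ii) We repeat this computation for $r\ge3$. The bound of Lemma 5.1(b) remains true if $\bar\sigma$ is replaced by the smaller shape $\sigma^1\vee\sigma^2\vee\tau$. Summation over each further shape $\sigma^l$ then produces a factor $\bar w$. Thus
$$n^2|\mathbb ET_{r,i}|^2\lesssim(\kappa n/s)^2(Kr)^{r+1}L^d\,\bar w^{\,r-2}.$$
By (5.1), $\|\bar U_r\|_*\lesssim(\kappa n/s)L^{d/2+1}(K\epsilon L^d)^{(r-2)/2}$. Summing over $r\ge3$ gives the claim. ∎

## References

Ambrosio, L., Gigli, N. and Savaré, G. (2008). *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed. Birkhäuser.

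Barlow, M. T. and Yor, M. (1982). Semi-martingale inequalities via the Garsia–Rodemich–Rumsey lemma, and applications to local times. *J. Funct. Anal.* 49.

Beck, J. (1985). Lower bounds on the approximation of the multivariate empirical process. *Z. Wahrsch. Verw. Gebiete* 70.

Bonis, T. (2020). Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. *Probab. Theory Related Fields* 178.

Borisov, I. S. (1982). Approximation of empirical fields that are constructed from vector observations with dependent coordinates. *Sibirsk. Mat. Zh.* 23.

Castelle, N. and Laurent-Bonvalot, F. (1998). Strong approximations of bivariate uniform empirical processes. *Ann. Inst. H. Poincaré Probab. Statist.* 34.

Cattaneo, M. D., Masini, R. P. and Underwood, W. G. (2026). Higher-order Yurinskii coupling. arXiv:2611.41795.

Cattaneo, M. D. and Yu, R. (2024). Strong approximations for empirical processes indexed by Lipschitz functions. arXiv:2406.04191.

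Csörgő, M. and Révész, P. (1981). *Strong Approximations in Probability and Statistics*. Academic Press.

Eldan, R., Mikulincer, D. and Zhai, A. (2020). The CLT in high dimensions: quantitative bounds via martingale embedding. *Ann. Probab.* 48.

Halász, G. (1981). On Roth's method in the theory of irregularities of point distributions. In *Recent Progress in Analytic Number Theory*, Vol. 2. Academic Press.

Haussmann, U. G. and Pardoux, E. (1986). Time reversal of diffusions. *Ann. Probab.* 14.

Hoffmann, M. and Dette, H. (2018). On detecting changes in the jumps of arbitrary size of a time-continuous stochastic process. arXiv:1802.08658.

Janson, S. (1997). *Gaussian Hilbert Spaces*. Cambridge University Press.

Kahane, J.-P. (1985). Sur le chaos multiplicatif. *Ann. Sci. Math. Québec* 9.

Komlós, J., Major, P. and Tusnády, G. (1975). An approximation of partial sums of independent RV's, and the sample DF. I. *Z. Wahrsch. Verw. Gebiete* 32.

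Lyons, T. J. and Zheng, W. (1988). A crossing estimate for the canonical process on a Dirichlet space and a tightness result. *Astérisque* 157–158.

Mancini, C. (2009). Non-parametric threshold estimation for models with stochastic diffusion coefficient and jumps. *Scand. J. Statist.* 36.

Massart, P. (1989). Strong approximation for multivariate empirical and related processes, via KMT constructions. *Ann. Probab.* 17.

Nikolov, A. (2017). Tighter bounds for the discrepancy of boxes and polytopes. *Mathematika* 63.

Pinelis, I. (1994). Optimum bounds for the distributions of martingales in Banach spaces. *Ann. Probab.* 22.

Rio, E. (1994). Local invariance principles and their application to density estimation. *Probab. Theory Related Fields* 98.

Rio, E. (1996). Vitesses de convergence dans le principe d'invariance faible pour la fonction de répartition empirique multivariée. *C. R. Acad. Sci. Paris Sér. I* 322.

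Rudelson, M. and Vershynin, R. (2013). Hanson–Wright inequality and sub-Gaussian concentration. *Electron. Commun. Probab.* 18.

Talagrand, M. (1994). The small ball problem for the Brownian sheet. *Ann. Probab.* 22.

Talagrand, M. (1996). New concentration inequalities in product spaces. *Invent. Math.* 126.

Tusnády, G. (1977). A remark on the approximation of the sample DF in the multidimensional case. *Period. Math. Hungar.* 8.

Wei, Z. (2026). Tight bounds for Tusnády's problem in the plane. arXiv:2610.08130.

Wengiel, N. (2026). Resolving Tusnády's problem. arXiv:2611.06998.
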